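# Hypoellipticity and a Single Determining Mode for the Three-Dimensional Navier–Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that one scalar measurement determines the solutions of the Navier–Stokes equations, in two and three dimensions and at every viscosity, when the force is generic or random. In a smooth bounded domain with no-slip walls, and for a residual set of smooth time-periodic forces, the first Stokes mode is determining for all Leray–Hopf solutions. Neither regularity nor smallness of the solutions is assumed.

On the torus, it suffices that the force be generic, or white in time, in finitely many directions satisfying a Hörmander condition. Every non-zero linear measurement is then determining, for example one velocity component at one point. For white noise, the measurement also identifies the viscosity and the deterministic force.

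The main tool is the non-cancellation principle for Wiener polynomials with non-adapted coefficients, on which Hairer and Mattingly based their theory of hypoellipticity. We apply it to the difference of two solutions. Time-independent forces are not covered.

## 1 Introduction

The goal of this article is to find finitely many measurements that determine the long-time behaviour of a three-dimensional viscous flow. We consider

$$du=\bigl(-\nu Au-B(u,u)+Pf\bigr)\,dt+\sum_{j=1}^n g_j\,dX_j(t)\tag{1.1}$$

in dimension $d\in\{2,3\}$. The domain $\mathcal O$ is either the torus $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ or a smooth bounded connected open set with no-slip walls. Here $P$ is the Leray projection, $A=-P\Delta$ and $B(u,v)=P(u\cdot\nabla)v$. We write

$$Q(u,v)=B(u,v)+B(v,u),\qquad Gz=\textstyle\sum_j z_jg_j .$$

On the torus, the $g_j$ are divergence-free trigonometric polynomials of mean zero and $X$ is a continuous path. In a bounded domain we take $G=0$. The space of smooth divergence-free fields, of mean zero or of compact support respectively, is denoted by $\mathcal S$. Its closure in $L^2$ is $H$. Solutions are understood in the sense of Leray and Hopf, as made precise in Section 2.

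### 1.1 Determining functionals and main results

Foias and Prodi [FP67] proved that two planar flows converge to each other as soon as sufficiently many of their low modes do. The same holds for nodal values [FT84] and for random forces [FL99]. The number of measurements in these results grows as $\nu\to0$. On $\mathbb T^2$, the bound of [JT93] is linear in the Grashof number.

Numbers independent of the parameters are known for one-dimensional equations [Kuk92, FK95]. Embedding theorems of Takens type also give very few generic observables [KR04, KKZ23], but they require a finite-dimensional attractor.

In three dimensions, the existence of a finite set of determining modes for Leray–Hopf solutions is a long-standing open problem. The result of [CFMT85] assumes regularity. Cheskidov, Dai and Kavlie [CDK18] treat weak solutions by means of a time-dependent wavenumber, which is bounded on average but may become infinite. Biswas and Price [BP21] impose a quantitative condition on the observed data. To our knowledge, no unconditional result is available for a general class of large forces.

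On the torus, a *sensor* is any vector-valued distribution $\phi$ that does not vanish on $\mathcal S$. Fourier coefficients and point values of one velocity component are examples. The signal $\langle\phi,u(t)\rangle$ is defined for almost every $t$ by Lemma 2.2. In a bounded domain, a sensor is an eigenfunction of $A$. Throughout, $w=u-\tilde u$ is the difference of two solutions.

**Definition 1.1.** Let $X=0$. A sensor $\phi$ is *determining* for $(\nu,f)$ if any two Leray–Hopf solutions on $[0,\infty)$ have the following properties.

1. If $\langle\phi,w\rangle=0$ almost everywhere on an interval, then $w=0$ on that interval.
2. If $\int_t^{t+1}1\wedge|\langle\phi,w(s)\rangle|\,ds\to0$ as $t\to\infty$, then $\int_t^{t+1}\|w(s)\|^2ds\to0$ and $w(t)\to0$ weakly in $H$. If $d=2$, the last convergence is strong.

The hypothesis in the second property holds in particular when $\langle\phi,w(t)\rangle\to0$. On the torus we use the bracket condition of [HM11, Assumption D.2], in the smooth topology.

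**Assumption A.1.** The smallest linear space that contains $g_1,\dots,g_n$ and is stable under $Q$ is dense in $\mathcal S$ for the $C^\infty$ topology.

**Theorem 1.2 (Smooth forces).**

(a) *Let $\mathcal O$ be a bounded domain and $\phi$ an eigenfunction of $A$. There is a residual set of forces $f\in C^\infty(\mathbb R/\mathbb Z\times\overline{\mathcal O};\mathbb R^d)$ for which $\phi$ is determining at every viscosity.*

(b) *Let $\mathcal O=\mathbb T^d$, let Assumption A.1 hold, and fix a smooth force $f_0$ of period $1$ in time. There is a residual set of $\eta\in C^\infty(\mathbb R/\mathbb Z;\mathbb R^n)$ such that, for $f=f_0+G\eta$, every sensor is determining at every viscosity.*

**Theorem 1.3 (White noise).** *Let $\mathcal O=\mathbb T^d$ and let Assumption A.1 hold. For almost every Brownian path $X$, the following holds. Let $u$ and $\tilde u$ be Leray–Hopf solutions on an interval $I$, with data $(\nu,f,X)$ and $(\tilde\nu,\tilde f,\tilde X)$. Here $f,\tilde f$ are smooth in $(t,x)$ and $\tilde X$ is continuous. Suppose that $\langle\phi,w\rangle=0$ almost everywhere on $I$, for some sensor $\phi$.*

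(a) *If $\tilde X=X$, then $u=\tilde u$, $\nu=\tilde\nu$ and $Pf=P\tilde f$ on $I$.*

(b) *If $\langle g_j,w\rangle=0$ on $I$ for all $j$, and $\phi|_{\mathcal S}$ is not a linear combination of the $g_j$, then $u=\tilde u$ on $I$ and $\nu=\tilde\nu$.*

*Moreover, fix $\nu$ and a smooth $f$ of period $1$ in time. Almost surely, for every sensor and any two Leray–Hopf solutions on $[0,\infty)$ with data $(\nu,f,X)$,*

$$\frac1T\int_0^T1\wedge|\langle\phi,w\rangle|\,dt\to0\quad\Longrightarrow\quad\frac1T\int_0^T1\wedge\|w\|\,dt\to0 .\tag{1.2}$$

In (a) and (b), the null set is independent of the viscosities, the forces, the sensor and the solutions. The solutions need not be adapted. Part (b) says that $n+1$ modes determine the flow even when the noise is not known. For comparison, the viscosity estimators of [CG11] are consistent as the number of observed modes tends to infinity, and [BH23] uses a number of modes that depends on the parameters.

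**Remark 1.4.** We settle the problem of determining modes for generic and for random forces, but not for every force. We also obtain no rate of convergence. Some condition on the force is needed for the first property in Definition 1.1. Indeed, if $f=0$, the solutions $0$ and $e^{-\nu N^2t}\sin(Nx_2)e_1$ share all Fourier modes of length less than $N$.

### 1.2 A short route through the article

The mechanism is contained in Sections 4 and 5, which can be read directly after this introduction. The remaining sections pass from smooth to weak solutions and from rough to generic forces.

### 1.3 How one signal yields many

Let $X=W$ be Brownian and write $u=v+GW$. On an interval of regularity, $v$ and $w$ are differentiable in time. If $\langle\phi,w\rangle$ vanishes, then so does its derivative, which gives

$$A_0(t)-\sum_jW_j(t)\,\langle\phi,Q(g_j,w(t))\rangle=0$$

with $A_0$ differentiable. The terms of such an expression cannot cancel. Each functional $\langle\phi,Q(g_j,w)\rangle$ therefore vanishes too, and the argument can be repeated.

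This is the idea that we take from Hairer and Mattingly [HM11]. They prove a quantitative non-cancellation theorem for Wiener polynomials, with an exceptional set independent of the coefficients [HM11, Theorem 7.1]. They then apply it to the adjoint linearisation to bound the Malliavin matrix. The qualitative form used here goes back to [MP06, BM07], and a related notion for bounded noise appears in [KNS20].

The independence of the exceptional set is what makes three dimensions accessible. It lets us choose the solutions, and their intervals of regularity, after the noise has been drawn. Since an arbitrarily short interval suffices, singular times play no role.

Two further ideas come from finite-dimensional control theory. These are the description of observability by Lie derivatives [HK77], and Sussmann's theorem that generic smooth inputs distinguish all distinguishable states [Sus79]. The new steps are the high-frequency argument that recovers $w$ from an arbitrary sensor, and the passage to weak solutions, to walls and to smooth forces.

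### 1.4 Satisfying the bracket condition

If $d=2$, Assumption A.1 holds for the four fields whose stream functions are $\cos x_1$, $\sin x_1$, $\cos(x_1+x_2)$ and $\sin(x_1+x_2)$; see [HM06]. If $d=3$, an explicit space of eight trigonometric fields that generates a dense subspace of every Sobolev space is given in [Ner15, Proposition 4.7]. Neither choice depends on $\nu$.

### 1.5 Structure of the article

Section 2 fixes the notion of solution. Section 3 reduces our theorems to a local statement about strong solutions. This statement is proved on the torus in Section 4, using the result on Wiener polynomials of Section 5. Section 6 treats white noise, no-slip walls and generic forces.

## 2 Functional analytic setup

Let $V=D(A^{1/2})$, with norm $\|\cdot\|_1$. The force $f$ is always continuous in time with values in $C^\infty(\overline{\mathcal O})$. We write $\Sigma\psi=\nabla\psi+(\nabla\psi)^T$ for the strain of $\psi$. If $\psi=P\psi$, $a\in\mathcal S$ and $b$ is divergence-free, integration by parts gives

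$$\langle\psi,Q(a,b)\rangle=-\langle\Sigma\psi,a\otimes b\rangle\tag{2.1}$$

whenever the pairings make sense.

**Definition 2.1.** A *Leray–Hopf solution* is a weak solution of (1.1) that is weakly continuous in $H$, belongs locally to $L^\infty H\cap L^2V$, and satisfies the following energy inequality. With $z=GX$, $y=z-GX$ and $v=u-z$,

$$\|v(t)\|^2\le\|v(s)\|^2+2\int_s^t\langle v,-\nu Au-B(u,z)+f-\dot y\rangle\,dr\tag{2.2}$$

for almost every $s$, called *admissible*, and all $t>s$. A solution is *strong* on a compact interval $J$ if it belongs to $C(J;V)\cap L^2(J;D(A))$.

Of course $y=0$ in this definition. We include it because (2.2) remains true for any $z$ such that $y=z-GX$ is $C^1$ with values in the range of $G$. To see this, expand $\|u-GX-y\|^2$ and use $y$ as a test function. For $X=0$ we recover the usual definition. Galerkin approximation provides global solutions for every continuous $X$ and every initial condition in $H$.

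**Lemma 2.2.**

1. *Suppose that $\nu$, $\nu^{-1}$, $\sup|X|$ and $\sup\|f\|$ are at most $K$. If $s$ is admissible and $\|u(s)\|_1\le K$, then $u$ is strong on $[s,s+\tau]$ and $\|u\|_1\le K'$ there. The constants $\tau,K'$ depend only on $K$, $G$ and $\mathcal O$.*
2. *On the torus, a strong solution is continuous from the interior of $J$ to $\mathcal S$.*
3. *Let $\nu_p\to\nu>0$, $X_p\to X$ uniformly and $f_p\to f$ in $C(J;C^\infty)$. Any corresponding sequence of strong solutions that is bounded in $C(J;V)$ has a subsequence converging in $C(J;H)$ to a strong solution. On the torus, it converges locally uniformly in $\mathcal S$ in the interior of $J$.*

*Proof.* For $X=0$ this is the classical local theory together with weak–strong uniqueness [CF88, Tem77]. The field $z=GX$ is bounded in every $C^k$ and contributes only lower-order terms to the equation for $v=u-z$. In particular, one still has

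$$\tfrac{d}{dt}\|v\|_1^2+\nu\|Av\|^2\le C(1+\|v\|_1^2)^3 .$$

The weak–strong estimate for a difference $w$ acquires only a term bounded by $C\|\nabla z\|_\infty\|w\|^2$. This gives the first claim. On the torus, for each integer $k\geq1$,

$$\tfrac d{dt}\|v\|_{H^k}^2+\nu\|v\|_{H^{k+1}}^2\le C_k(1+\|v\|_\infty^2)(1+\|v\|_{H^k}^2).$$

Since $v\in L^2H^2\subset L^2L^\infty$, induction on $k$ gives the second claim, with uniform bounds. In the third claim, $\partial_tv_p$ is bounded in $L^2(J;H)$, so the Arzelà–Ascoli theorem applies. ∎

In particular, a Leray–Hopf solution is locally strong on an open set of times of full measure.

## 3 Abstract determination results

We call the data $(\nu,f,X)$ *observable* by $\phi$ if any two strong solutions on a compact interval, with $\langle\phi,w\rangle=0$ in its interior, coincide on that interval.

**Proposition 3.1.** *If $(\nu,f,X)$ is observable, then two Leray–Hopf solutions with $\langle\phi,w\rangle=0$ almost everywhere on an interval coincide on it.*

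*Proof.* For almost every $s$, both solutions are strong on some $[s,s+\tau]$, so that $w(s)=0$. Weak continuity extends this to every $s$. ∎

**Proposition 3.2.** *Let $\mathcal K\subset C([0,1];\mathbb R^n)$ be compact, and suppose that $(\nu,f,X)$ is observable by $\phi$ for all $X\in\mathcal K$. For all $R,\varepsilon>0$ there is $\delta>0$ with the following property. Let $u,\tilde u$ be Leray–Hopf solutions on $[0,1]$, driven by the same $X\in\mathcal K$, each satisfying*

$$\sup_{[0,1]}\|u\|^2+\int_0^1\|u\|_1^2\,dt\le R .\tag{3.1}$$

*Then $\int_0^11\wedge|\langle\phi,w\rangle|\,dt\le\delta$ implies $\int_0^1\|w\|^2dt\le\varepsilon$.*

*Proof.* Otherwise there are $X_p,u_p,\tilde u_p$ such that $\langle\phi,w_p\rangle\to0$ in measure and $\int\|w_p\|^2>\varepsilon$. Since $\|w_p\|^2\le4R$, the set where $\|w_p\|^2>\varepsilon/2$ has measure at least $\kappa=\varepsilon/(8R)$. By Chebyshev's inequality, this set contains a time $s_p\le1-\kappa/4$, admissible for both solutions, at which

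$$\|u_p(s_p)\|_1^2+\|\tilde u_p(s_p)\|_1^2\le8R/\kappa .$$

By Lemma 2.2, both solutions are strong and uniformly bounded in $V$ on $[s_p,s_p+\tau]$, with $\tau$ independent of $p$.

Pass to a subsequence along which $s_p\to s$ and $X_p\to X\in\mathcal K$, and apply the last part of Lemma 2.2 after a time shift. We obtain two strong solutions on $[s,s+\tau]$ with data $(\nu,f,X)$. They satisfy $\langle\phi,w\rangle=0$ in the interior and $\|w(s)\|^2\ge\varepsilon/2$. This contradicts observability. ∎

**Corollary 3.3.** *If $f$ has period $1$ and $(\nu,f,0)$ is observable by $\phi$, then $\phi$ is determining.*

*Proof.* The first property is Proposition 3.1. By (2.2), every solution satisfies (3.1) on the intervals $[\ell,\ell+1]$, with $R$ independent of $\ell\in\mathbb N$. Proposition 3.2 with $\mathcal K=\{0\}$ then gives $\int_t^{t+1}\|w\|^2\to0$.

The derivative $\partial_tw$ is bounded in $L^2(t,t+1;D(A^{-1}))$, uniformly in $t$. Hence $w(t)\to0$ in $D(A^{-1})$, and so weakly in $H$. If $d=2$, strong convergence follows from the standard bound $\|w(t)\|^2\le\|w(s)\|^2\exp(C\int_s^t\|u\|_1^2)$. ∎

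## 4 A Hörmander-type theorem for pairs of solutions

Call a path $W$ in $\mathbb R^n$ *typical* if it is locally Hölder continuous of exponent $7/16$ and, on every dyadic interval $J$,

$$\sum\delta W_i\,\delta W_j\to\delta_{ij}|J|\tag{4.1}$$

along the dyadic partitions of $J$. The typical paths form a Borel set of full Wiener measure. We say that $X$ is *of Brownian type* if $X^{(m)}=cW$ for some $m\ge0$, some $c\ne0$ and some typical $W$.

**Theorem 4.1.** *Let $\mathcal O=\mathbb T^d$, let Assumption A.1 hold, and let $X$ be of Brownian type on an open interval $I$. Let $u,\tilde u\in C(I;\mathcal S)$ solve (1.1) with data $(\nu,f,X)$ and $(\tilde\nu,\tilde f,\tilde X)$, where $f,\tilde f$ are smooth. Assume one of the following:*

- *$\tilde X=X$, in which case we set $\Pi=0$;*
- *$\Pi w=0$, where $\Pi$ is the orthogonal projection onto the range of $G$.*

*Write $\Pi^\perp=1-\Pi$. If $\phi$ does not vanish on $\Pi^\perp\mathcal S$ and $\langle\phi,w\rangle=0$ on $I$, then $\nu=\tilde\nu$ and $w=0$.*

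The proof occupies the rest of this section.

### 4.1 Polynomials that vanish along the trajectory

Set $\mu=\nu-\tilde\nu$ and $\xi=(u,w,\eta_1,\dots,\eta_m)$, where $\eta_l=X^{(l)}$. Let $Y_0(t,\xi)$ be the vector field with components

$$\begin{aligned}
u:&\quad-\nu Au-B(u,u)+Pf+G\eta_1,\\
w:&\quad\Pi^\perp\bigl(-\mu Au-\tilde\nu Aw-Q(u,w)+B(w,w)+P(f-\tilde f)\bigr),\\
\eta_l:&\quad\eta_{l+1}\ \text{ if }l<m,\qquad0\ \text{ if }l=m .
\end{aligned}$$

If $m=0$, the variables $\eta_l$ are omitted and we set $Y_j=(g_j,0)$. Otherwise, $Y_j$ is the $j$th unit vector in the variable $\eta_m$. In all cases,

$$\bar\xi_t=\xi_t-c\sum_jW_j(t)Y_j$$

is $C^1$ in every Sobolev norm, with derivative $Y_0(t,\xi_t)$.

Let $\mathcal F$ be the space of functions $\Psi(t,\xi)$ that are polynomials in $\xi$, continuous for some Sobolev norm, with coefficients smooth in $t$. It is stable under the derivative $\partial_e$ in any smooth constant direction $e$. It is also stable under $\mathcal D=\partial_t+Y_0\cdot\nabla_\xi$, since $Y_0$ is a polynomial that loses only two derivatives. Define

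$$\mathcal I=\{\Psi\in\mathcal F:\Psi(t,\xi_t)=0\text{ for all }t\in I\}.$$

**Lemma 4.2.** *The space $\mathcal I$ is stable under $\mathcal D$ and under each $\partial_{Y_j}$.*

*Proof.* For $\Psi\in\mathcal I$, put $p(t,z)=\Psi(t,\bar\xi_t+c\sum_jz_jY_j)$. This is a polynomial in $z$ with $C^1$ coefficients, and $p(t,W_t)=0$. By Proposition 5.1 below, $p$ vanishes identically. Differentiate it in $t$ and in $z_j$, and then set $z=W_t$. ∎

### 4.2 The iteration step

For $h\in\mathcal S$, write $\partial_h$ for the derivative in the direction $h$ of the variable $u$, with all other variables fixed.

**Lemma 4.3.** *The space $\mathcal I$ is stable under $\partial_h$ for every $h\in\mathcal S$.*

*Proof.* Operators that preserve $\mathcal I$ are closed under commutators, and $[\partial_e,\mathcal D]=(\partial_eY_0)\cdot\nabla_\xi$. Starting from $Y_j$ and taking $m$ commutators with $\mathcal D$, we move down through the variables $\eta_m,\dots,\eta_1$ and arrive at $\partial_{g_j}$.

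The $w$-component of $Y_0$ is affine in $u$, so

$$[\partial_{h'},[\partial_h,\mathcal D]]=-\partial_{Q(h,h')} .$$

The linear space of those $h$ for which $\partial_h$ preserves $\mathcal I$ thus contains the $g_j$ and is stable under $Q$. It is closed in $\mathcal S$, since $\partial_h\Psi(t,\xi_t)$ is continuous in $h$. Assumption A.1 completes the proof. ∎

Suppose that $\Psi=\langle\chi,w\rangle+\text{const}$ belongs to $\mathcal I$. Then so does

$$\partial_h\mathcal D\Psi=-\langle\chi,\Pi^\perp(\mu Ah+Q(h,w))\rangle,$$

which has the same form. We apply this twice, starting from $\langle\phi,w\rangle$.

Let $\psi$ be the distribution $b\mapsto\langle\phi,\Pi^\perp Pb\rangle$. It is non-zero, divergence-free and of mean zero. Since $\operatorname{div}\Sigma\psi=\Delta\psi$, we have $\Sigma\psi\ne0$. By (2.1),

$$\bigl\langle\Sigma\psi,\;h_1\otimes\Pi^\perp\bigl(\mu Ah_2+Q(h_2,w(t))\bigr)\bigr\rangle=0\tag{4.2}$$

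for all $t\in I$ and $h_1,h_2\in\mathcal S$. By bilinearity, $h_1$ and $h_2$ may be complex.

### 4.3 The high-frequency limit

**Lemma 4.4.** *We have $\mu=0$, and $w(t)$ vanishes on the support of $\Sigma\psi$ for every $t\in I$.*

*Proof.* Fix $k\in\mathbb Z^d\setminus\{0\}$ and $a\perp k$. Let $E_N=e^{iNk\cdot x}$, and let $\pi_k$ be the orthogonal projection onto $k^\perp$. For every smooth field $b$,

$$\overline{E_N}\,P(bE_N)\to\pi_kb,\qquad\overline{E_N}\,\Pi P(bE_N)\to0\qquad\text{in }C^\infty .$$

The first limit follows by dominated convergence of Fourier coefficients, since $\pi_{Nk+l}\to\pi_k$ for each $l$. The second holds because $\langle bE_N,g_j\rangle$ decays faster than any power of $N$.

For a smooth scalar function $\theta$, take $h_1=P(\theta a\overline{E_N})$ and $h_2=aE_N$. We have

$$Q(h_2,w)=P\bigl[\bigl(iN(k\cdot w)a+(a\cdot\nabla)w\bigr)E_N\bigr].$$

Consequently, in $C^\infty$,

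$$E_Nh_1\to\theta a,\qquad N^{-2}\overline{E_N}\,\Pi^\perp Ah_2\to|k|^2a,\qquad N^{-1}\overline{E_N}\,\Pi^\perp Q(h_2,w)\to i(k\cdot w)a .$$

Dividing (4.2) by $N^2$ and letting $N\to\infty$ gives $\mu\,\Sigma\psi(a,a)=0$. Every rational vector $a$ is orthogonal to some $k$, so $\mu\Sigma\psi=0$ and hence $\mu=0$. Dividing by $N$ instead now gives the identity of distributions

$$(k\cdot w(t))\,\Sigma\psi(a,a)=0\qquad\text{whenever }a\perp k .\tag{4.3}$$

Suppose that $w(t,x_0)\ne0$. For every rational $a$ not parallel to $w(t,x_0)$, there is an integer vector $k\perp a$ with $k\cdot w(t,x_0)\ne0$. Thus $\Sigma\psi(a,a)$ vanishes near $x_0$. Finitely many of these matrices $a\otimes a$ span the symmetric matrices, so $x_0\notin\operatorname{supp}\Sigma\psi$. ∎

### 4.4 Proof of Theorem 4.1

Choose $x_0\in\operatorname{supp}\Sigma\psi$. By Lemma 4.4, $w(t,x_0)=0$ for all $t\in I$. We may therefore repeat the argument with the sensor $\delta_{x_0}e_1$, for which the distribution $\psi$ becomes $\psi_0=\Pi^\perp P(\delta_{x_0}e_1)$.

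Let $\Gamma$ be the Green function of $\Delta$ on the torus. Away from $x_0$, the field $\psi_0$ equals $-\nabla\partial_1\Gamma(\cdot-x_0)$ plus a trigonometric polynomial. Hence $\Sigma\psi_0$ is real analytic on the connected set $\mathbb T^d\setminus\{x_0\}$ and unbounded near $x_0$. Its support is therefore the whole torus, and Lemma 4.4 gives $w=0$. ∎

## 5 Wiener polynomials

The following is the qualitative form of [HM11, Theorem 7.1]. We allow Hölder coefficients, as is needed near walls. The proof is the quadratic variation argument of [MP06, BM07].

**Proposition 5.1.** *Let $W$ be typical. Let $p(t,z)$ be a polynomial in $z\in\mathbb R^n$ whose coefficients are locally Hölder continuous of exponent $\gamma>1/2$ on an open interval $I$. If $p(t,W_t)=0$ on $I$, then $p$ vanishes identically.*

*Proof.* Put $a(t)=\nabla_zp(t,W_t)$ and fix a compact dyadic interval $J\subset I$. For $s,t\in J$, Taylor's formula gives

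$$|a(s)\cdot(W_t-W_s)|\le C\bigl(|t-s|^\gamma+|W_t-W_s|^2\bigr).$$

Square this inequality and sum over a dyadic partition of $J$. As the mesh tends to zero, the right-hand side tends to zero, because $2\gamma>1$ and

$$\sum|\delta W|^4\le\max|\delta W|^2\sum|\delta W|^2 .$$

The left-hand side tends to $\int_J|a|^2dt$. This follows from (4.1) by approximating $a$ uniformly by dyadic step functions. Thus $a=0$.

Applying this repeatedly, we find that all $z$-derivatives of $p(t,\cdot)$ vanish at $W_t$. Since $p(t,\cdot)$ is a polynomial, it is zero. ∎

## 6 Applications

### 6.1 White noise on the torus

*Proof of Theorem 1.3.* Let $X$ be typical. For almost every $s\in I$, both solutions are strong on some $[s,s+\tau]$, and Theorem 4.1 applies in its interior. Hence $\nu=\tilde\nu$ and $w(s)=0$. Weak continuity gives $w=0$ on $I$. In case (a), subtracting the equations gives $Pf=P\tilde f$.

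We turn to (1.2), starting with an energy bound obtained by the device of [CF94]. Extend $X$ to a two-sided Brownian motion, and let $z$ be the stationary solution of $dz=-\alpha z\,dt+G\,dX$. By (2.2), $v=u-z$ satisfies

$$\frac d{dt}\|v\|^2+\frac\nu2\|v\|_1^2\le-\Bigl(\frac\nu2-C_0\|z\|\Bigr)\|v\|^2+C_\alpha(1+\|z\|^4)\tag{6.1}$$

in the sense of distributions, with $C_0$ independent of $\alpha$. Choose $\alpha$ so large that $C_0\mathbf E\|z\|<\nu/2$. By the ergodic theorem, the stationary process

$$r(t)=C_\alpha\int_{-\infty}^t\exp\Bigl(-\int_s^t\bigl(\tfrac\nu2-C_0\|z\|\bigr)\Bigr)\bigl(1+\|z(s)\|^4\bigr)\,ds$$

is almost surely finite. Moreover, every solution satisfies $\|v(t)\|^2\le r(t)+1$ for large $t$. Integrating (6.1), we obtain a stationary ergodic sequence of finite random variables $R_\ell$ with the following property: every solution satisfies (3.1) on $[\ell,\ell+1]$ with $R=R_\ell$, for all large $\ell$.

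Fix $\varepsilon>0$ and choose $R$ with $\mathbf P(R_0>R)<\varepsilon$. Choose also a compact set $\mathcal K$ of typical paths on $[0,1]$, of Wiener measure greater than $1-\varepsilon$. Almost surely, the integers $\ell$ for which

$$R_\ell>R\quad\text{or}\quad X(\ell+\cdot)-X(\ell)\notin\mathcal K$$

have density at most $2\varepsilon$. This event does not involve the sensor or the solutions.

By Theorem 4.1, Proposition 3.2 applies to $\mathcal K$. Let $\delta$ correspond to $R$ and $\varepsilon^2$. Under the hypothesis of (1.2), the integers with $\int_\ell^{\ell+1}1\wedge|\langle\phi,w\rangle|>\delta$ have density zero. For all remaining large $\ell$, we have $\int_\ell^{\ell+1}\|w\|\le\varepsilon$. The upper limit of the second average in (1.2) is therefore at most $3\varepsilon$. Letting $\varepsilon\to0$ along a sequence completes the proof. ∎

### 6.2 No-slip walls

Let $\mathcal O$ be a bounded domain. The iterated derivatives of Section 4 are not available here, because of compatibility conditions at the wall. We use only two steps of the iteration, with compactly supported directions.

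For $h\in\mathcal S$, set $T_h\psi=P[(\Sigma\psi)h]$. The projection $P$ is bounded on every $H^k(\mathcal O)$, so $T_h$ preserves $H\cap C^\infty(\overline{\mathcal O})$. By (2.1), $\langle\psi,Q(h,w)\rangle=-\langle T_h\psi,w\rangle$.

**Lemma 6.1.** *Let $f=f_1+\sum_{j=1}^n\zeta_j(t)h_j$, where $f_1$ is smooth, $h_j\in\mathcal S$ and $\zeta$ is of Brownian type. Let $u,\tilde u$ be strong solutions on $J$ with this force and the same viscosity. If $\psi\in H\cap C^\infty(\overline{\mathcal O})$ and $\langle\psi,w\rangle=0$ on $J$, then $\langle T_{h_j}\psi,w\rangle=0$ on $J$ for every $j$.*

*Proof.* All Hölder spaces below refer to time and are local in the interior of $J$. Suppose that $\zeta^{(m)}=cW$. Let $Z$ be a primitive of $\zeta$, and set $y=\sum_jZ_jh_j$. Then $Z\in C^{\beta_*}$ with $\beta_*=m+1+\frac7{16}$. The field $v=u-y$ solves

$$\partial_tv+\nu Av=Pf_1-\nu Ay-B(v+y,v+y).\tag{6.2}$$

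We claim that

$$v\in C^{\beta_*+1/8}\bigl(D(A^{7/8})\bigr).\tag{6.3}$$

The Hölder and Sobolev inequalities give

$$\|A^{-1/4}B(a,b)\|\le C\|a\|_1\|b\|_1,\qquad\|B(a,b)\|\le C\|A^{5/8}a\|\,\|A^{5/8}b\| .$$

By the first bound, the right-hand side of (6.2) is continuous with values in $D(A^{-1/4})$. Smoothing by the Stokes semigroup then gives $v\in C^{1/16}(D(A^{5/8}))$.

Suppose now that $v\in C^\beta(D(A^{5/8}))$, where $\beta\le\beta_*$ is an odd multiple of $\frac1{16}$. By the second bound, the right-hand side of (6.2) belongs to $C^\beta(H)$. We use maximal Hölder regularity [Lun95, Chapter 4]: for non-integer $\beta$, if $\partial_tv+\nu Av\in C^\beta(H)$, then $v\in C^\beta(D(A))\cap C^{\beta+1}(H)$.

Apply the inequality $\|A^{7/8}b\|\le\|Ab\|^{7/8}\|b\|^{1/8}$ to finite differences of $v$ of high order. This gives $v\in C^{\beta+1/8}(D(A^{7/8}))$. Finitely many repetitions prove (6.3), and the same holds for $\tilde v=\tilde u-y$.

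Differentiating $\langle\psi,w\rangle=0$, we obtain

$$\sum_jZ_ja_j=\nu\langle\psi,Aw\rangle+\langle\psi,B(v,v)-B(\tilde v,\tilde v)\rangle,\qquad a_j=\langle T_{h_j}\psi,w\rangle .$$

The space $D(A^{1/8})=H\cap H^{1/4}(\mathcal O)$ carries no boundary condition beyond that of $H$ [FM70]. Hence $\langle\psi,Aw\rangle=\langle A^{1/8}\psi,A^{7/8}w\rangle$. By (6.3), both the right-hand side above and the $a_j$ belong to $C^{m+1+9/16}$.

Differentiating $m+1$ times, we find that $c\sum_jW_ja_j\in C^{9/16}$. Proposition 5.1, applied to a polynomial of degree one, gives $a_j=0$. ∎

**Lemma 6.2.** *Let $\phi$ be an eigenfunction of $A$ and let $w\in H$. If $\langle T_{h'}T_h\phi,w\rangle=0$ for all $h,h'\in\mathcal S$, then $w=0$.*

*Proof.* Fix rational vectors $k\neq0$ and $a\perp k$, and let $E_N$ and $\pi_k$ be as before. For $b\in C_c^\infty(\mathcal O;k^\perp)$, define

$$h_N[b]=\operatorname{div}\Bigl(\frac{b\otimes k-k\otimes b}{iN|k|^2}\,E_N\Bigr)=\bigl(b+O(N^{-1})\bigr)E_N ,$$

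where the error is measured in $C_c^\infty$. This field is divergence-free, because the matrix is antisymmetric.

Take $h=h_N[\theta a]$ and $h'=h_{-N}[\theta'a]$, where $\theta,\theta'\in C_c^\infty(\mathcal O)$ and $\theta'=1$ on the support of $\theta$. With $b=\theta(\Sigma\phi)a$, we have

$$(\Sigma\phi)h=h_N[\pi_kb]+\nabla\Bigl(\frac{k\cdot b}{iN|k|^2}E_N\Bigr)+r_N,\qquad\|r_N\|_{H^1}\le C .$$

Thus $T_h\phi=h_N[\pi_kb]+Pr_N$, and

$$\Sigma(T_h\phi)=iN(k\otimes\pi_kb+\pi_kb\otimes k)E_N+O(1)\quad\text{in }L^2 .$$

It follows that $\Sigma(T_h\phi)h'=iN(a\cdot b)k+O(1)$ in $L^2$. Pairing with $w$ and dividing by $N$ gives

$$\int\theta\,\Sigma\phi(a,a)\,(k\cdot w)\,dx=0 .$$

As after (4.3), we conclude that $w=0$ at almost every point where $\Sigma\phi\ne0$.

The pressure associated with $\phi$ is harmonic, so $\phi$ is real analytic in $\mathcal O$. Since $\|\Sigma\phi\|^2=2\|\nabla\phi\|^2>0$, the strain is non-zero almost everywhere. ∎

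### 6.3 Generic smooth forces

*Proof of Theorem 1.2.* By Corollary 3.3, it suffices to prove that a generic force gives observable data, for all viscosities and all the sensors in question. Let $\mathcal P$ be the Fréchet space of forces in (a), or the affine space $f_0+G\,C^\infty(\mathbb R/\mathbb Z;\mathbb R^n)$ in (b).

In case (a), put $\Phi=\{\phi\}$. In case (b), identify a sensor with its Leray projection, and let $\Phi$ range over the countable family of sets

$$\{\phi:\|\phi\|_{H^{-s}}\le L,\ \|\phi\|_{H^{-s-1}}\ge1/L\},\qquad s,L\in\mathbb N .$$

These sets are compact in $H^{-s-1}$ and cover all sensors.

Let $J$ be a compact interval with rational endpoints, length less than one and midpoint $t_J$, and let $M\in\mathbb N$. Define $\mathcal B=\mathcal B(J,M,\Phi)$ as the set of forces in $C(\mathbb R/\mathbb Z;C^\infty)$ for which there exist $\nu\in[1/M,M]$, $\phi\in\Phi$ and two strong solutions on $J$ such that

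$$\sup_J\bigl(\|u\|_1\vee\|\tilde u\|_1\bigr)\le M,\qquad\|w(t_J)\|\ge1/M,\qquad\langle\phi,w\rangle=0\text{ in the interior of }J .$$

Every force for which observability fails belongs to one of these countably many sets. Each of them is closed, by Lemma 2.2. It remains to show that $\mathcal B\cap\mathcal P$ has empty interior in $\mathcal P$.

We first choose finitely many directions $h_j$. In case (b), take $h_j=g_j$. In case (a), the set

$$\mathcal W=\{w\in V:\|w\|_1\le2M,\ \|w\|\ge1/M\}$$

is compact in $H$. By Lemma 6.2, there are $h_1,\dots,h_n\in\mathcal S$ such that every $w\in\mathcal W$ satisfies $\langle T_{h_i}T_{h_j}\phi,w\rangle\ne0$ for some $i,j$.

Suppose that $f_1$ is an interior point of $\mathcal B\cap\mathcal P$. Then there are $m$ and $\varepsilon>0$ such that

$$f_1+\sum_j\zeta_jh_j\in\mathcal B$$

for every smooth periodic $\zeta$ with $\|\zeta\|_{C^m}<\varepsilon$. Since $\mathcal B$ is closed, mollification extends this to all periodic $\zeta\in C^m$ satisfying the same bound.

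Among these is a $\zeta$ that is of Brownian type on $J$. To construct it, multiply an $m$-fold primitive of a typical path by a smooth cutoff that equals one on $J$ and is supported in an interval of length less than one. Then extend periodically and multiply by a small constant.

Consider the pair of solutions that the definition of $\mathcal B$ associates with this force. In case (b), they solve (1.1) with the smooth force $f_1$ and the driver $X=\int\zeta$, which is of Brownian type on $J$. Theorem 4.1 gives $w(t_J)=0$, a contradiction.

In case (a), two applications of Lemma 6.1 give $\langle T_{h_i}T_{h_j}\phi,w(t_J)\rangle=0$ for all $i,j$. Since $w(t_J)\in\mathcal W$, this contradicts the choice of the $h_j$. Each $\mathcal B\cap\mathcal P$ is therefore nowhere dense, which completes the proof. ∎
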